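\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\vL}{\varLambda}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\tr}{tr}
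\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Absolutely continuous spectrum of inflation rules]
{Absolutely continuous spectrum of inflation rules:\\[2mm]
A criterion, two obstructions and some examples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a primitive aperiodic inflation rule on the line has an
absolutely continuous spectral component if and only if some
decoration of its prototiles with finitely many point masses has a
non-zero, finitely supported autocorrelation. In this case, the
multiplier $\lambda$ lies in a cyclotomic field, and the substitution
matrix has an eigenvalue of modulus $\sqrt{\lambda}$. It follows that
every primitive substitution with irreducible characteristic polynomial
has singular spectrum, as does every bar swap extension of a pure point
inflation with irrational multiplier. We also construct two inflations
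with irrational multiplier and a Lebesgue component, one of which is
weakly mixing.
\end{abstract}

\maketitle

\section{Introduction}

A basic question in the spectral theory of primitive substitutions is
when an absolutely continuous component can occur. For constant length
$q$, it can be attacked with the methods of Queff\'elec \cite{Q} and
Bartlett \cite{Bart}. In that case, Berlinkov and Solomyak \cite{BeSo}
proved that such a component requires an eigenvalue of modulus
$\sqrt{q}$ of the substitution matrix. The known examples, namely the
Rudin--Shapiro sequence and its relatives \cite{Frank,CGS,FM}, are of
constant length; compare the discussion in \cite{BuSo}.

Much less is known in general. Baake and G\"ahler \cite{BG} derived
exact renormalisation relations for the pair correlations of inflation
tilings with natural tile lengths. They also proved that one particular
bar swap extension of the silver mean chain has mixed singular
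spectrum. The relations later led to a sufficient condition for
singularity, which asks that a Lyapunov exponent of the Fourier matrix
cocycle be smaller than $\log\sqrt{\lambda}$, where $\lambda$ is the
inflation multiplier \cite{BFGR,BGM}. Bufetov and Solomyak \cite{BuSo}
obtained such a condition for the symbolic shift when the
characteristic polynomial is irreducible, and Yaari \cite{Yaari}
extended it to reducible ones. The inequality has to be established
separately for each rule or family of rules; see \cite{RS} for a large
class of examples and \cite{Survey} for a recent survey.

Here, we treat all primitive aperiodic inflation rules in one dimension
at once. Theorem~\ref{thm:main} states that absolutely continuous
spectrum always arises as in the Rudin--Shapiro chain, through the
exact vanishing of all but finitely many autocorrelation coefficients
of a suitable decoration. It also extends the eigenvalue condition of
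\cite{BeSo} to all inflation rules, and adds an arithmetic obstruction:
$\lambda$ must lie in a cyclotomic field. Together, the two conditions
remove the Lyapunov hypothesis from the main theorem of \cite{BuSo}
(Corollary~\ref{coro:irred}). Theorem~\ref{thm:twist} extends the
singularity result of \cite{BG} from one example to all $k$-fold
twisted extensions of all pure point inflations, unless
$\lambda\in\QQ(\ee^{2\pi\ii/k})$. This exception is needed, as
Theorem~\ref{thm:ex} shows.

We proceed as follows. Section~\ref{sec:prelim} lifts the pair
correlations to a torus, as was done for the cocycle in
\cite{BFGR,BuSo}. In Section~\ref{sec:overlap}, we use Solomyak's
overlaps \cite{Sol} to cover an arbitrary inflation by one with a
finite symmetry group that accounts for all persistent overlaps. This
step is modelled on Queff\'elec's ergodic classes \cite{Q}, on the
group extensions of constant length substitutions in \cite{LM}, and on
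Barge's use of non-coincident tiles in the Pisot case \cite{Barge}.
Section~\ref{sec:rational} contains the central argument, and
Section~\ref{sec:main} completes the proof of the main theorem. Twisted
extensions and examples follow in Section~\ref{sec:twist}.

\section{Preliminaries}\label{sec:prelim}

Let $\varrho$ be a primitive inflation rule on $\RR$ with alphabet
$\cA$, substitution matrix $M$ and multiplier $\lambda>1$; see
\cite{TAO,Q,Sol} for background. Its hull is strictly ergodic and
linearly repetitive. All other conjugates of $\lambda$ are eigenvalues
of $M$ and thus smaller in modulus, so $\QQ(\lambda^n)=\QQ(\lambda)$
for all $n\ge1$. For the purposes of our theorems, we may therefore
replace $\varrho$ by a power at any time.

The prototiles are intervals $I_i$ of length $\ell_i$ with endpoints in
$\QQ(\lambda)$, and $\lambda I_j$ is dissected into the tiles $I_i+t$
with $t\in T_{ij}$. We fix a finitely generated $\ZZ[\lambda]$-module
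$L\subset\QQ(\lambda)$ that contains all $T_{ij}$, and a tiling
$\{I_i+x\mid i\in\cA,\ x\in\vL_i\}$ in the hull that is fixed by
$\varrho$ and has $\vL_i\subset L$. For a power of $\varrho$, this is
possible with the \emph{standard choice} $I_i=[0,\ell_i]$ and
$L=\sum_i\ZZ\ell_i$. The group $L$ is a lattice in
$L\otimes\RR\simeq\RR^d$, where $d$ is the degree of $\lambda$. We
write $|x|$ for the modulus of $x\in L$ as a real number, and fix a
norm on $L\otimes\RR$ with $|x|\le\|x\|$.

Let $\TT$ be the $d$-torus dual to $L$, with characters $e_x$ for
$x\in L$. Let $\cP$ be the ring of trigonometric polynomials on $\TT$,
$K$ its field of fractions, and $\cS$ the $\cP$-module of all formal
series $a=\sum_{x\in L}a(x)e_x$. We identify $a$ with the Dirac comb
$\sum_x a(x)\delta_x$ when its support is locally finite in $\RR$, and
then call $a$ \emph{locally finite}. Put
\[
  \overline{a}=\sum_x\overline{a(x)}\,e_{-x}\quad\text{and}\quad
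  \varphi(a)=\sum_x a(x)\,e_{\lambda x},
\]
and write $X^\dagger=\overline{X}^{\,T}$ for matrices. On $K$, the map
$\varphi$ is the composition with an ergodic endomorphism $A$ of $\TT$,
so its fixed field is $\CC$.

The \emph{Fourier matrix} $B$ has the entries
$B_{ij}=\sum_{t\in T_{ij}}e_t$, and that of $\varrho^n$ is
$B^{(n)}=B\varphi(B)\cdots\varphi^{n-1}(B)$. Define a column $\omega$
and the \emph{pair correlation matrix} $\nu$ by
\[
  \omega_i=\sum_{x\in\vL_i}e_x\quad\text{and}\quad
  \nu_{ij}=\sum_{z\in L}\dens\bigl(\vL_i\cap(\vL_j+z)\bigr)\,e_z .
\]
The fixed point property, and the renormalisation relations
\cite{BG,BGM} that follow from it, read
\begin{equation}\label{eq:reno}
  \omega=B\varphi(\omega)\quad\text{and}\quad \nu=\cR\nu,
  \quad\text{where } \cR X:=\lambda^{-1}B\varphi(X)B^\dagger .
\end{equation}
A row $f\in\cP^{\cA}$ describes a decoration of the prototiles, and the
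comb $f\omega$ has the autocorrelation $f\nu f^\dagger$. By Bochner's
theorem, $\nu$ is the Fourier series of a positive semi-definite matrix
measure on $\TT$, which we also call $\nu$. Up to finitely many
offsets, each $z\in\supp(\nu)$ is a signed sum of $O(1+|z|)$ tile
lengths, so
\begin{equation}\label{eq:cone}
  \|z\|\le C(1+|z|)\quad\text{for all } z\in\supp(\nu).
\end{equation}

Call a $\QQ$-linear map $s\colon\QQ(\lambda)\to\RR$ \emph{admissible}
if all $s(\ell_i)$ are positive, and let $\XX_s$ be the translation
dynamical system of the tilings with tile lengths $s(\ell_i)$. The
natural lengths correspond to $s=\mathrm{id}$. We say that the spectrum
is \emph{singular} when it has no absolutely continuous component.

\begin{lemma}\label{lem:torus}
Let $\varrho$ be aperiodic and $s$ admissible. If $\nu$ is singular
with respect to Haar measure on $\TT$, then $\XX_s$ has singular
spectrum. If\/ $0\ne f\nu f^\dagger\in\cP$ for some $f\in\cP^{\cA}$,
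then it does not.
\end{lemma}

\begin{proof}
Put $s_n(x)=s(\lambda^nx)$. Since $s$ is a linear combination of the
field embeddings, the functionals $\lambda^{-n}s_n$ on $L\otimes\RR$
converge to $x\mapsto cx$. Here $c>0$, as supertile lengths grow like
$\lambda^n$. Let $\sigma_n$ be the inverse Fourier transform of the
matrix measure $\sum_z\nu(z)\delta_{s_n(z)}$ on $\RR$, and $h_n$ the
density of its absolutely continuous part. Up to a constant, $\sigma_n$
is the diffraction matrix of the level-$n$ supertile positions. By
Dworkin's argument, it yields the spectral measures of all functions
that depend only on the type and position of the level-$n$ supertile at
the origin. By recognisability, these functions, for $n\ge0$, are dense
in $L^2(\XX_s)$. Thus, the spectrum is singular if and only if all
$h_n$ vanish.

The second claim follows, because the image of $f\nu f^\dagger$ under
$s_n$ is a non-zero, finitely supported measure for large $n$.

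For the first claim, it suffices to show $h_0=0$, as each $s_n$ is
admissible. We use the idea behind the semicontinuity of the affinity
of measures \cite{CKM}. Given $\varepsilon>0$, singularity provides a
strictly positive $p\in\cP$ with $\int p\dd(\tr\nu)<\varepsilon$ and
$\int p^{-1}\dd\theta<\varepsilon$. Let $J$ be a bounded interval, and
let $\psi\ge1_J$ be a Schwartz function with compactly supported
Fourier transform. Write $\theta_{k,n}\in\TT$ for the character
$x\mapsto\ee^{2\pi\ii ks_n(x)}$. We have $|s_n(z)|\to\infty$ for each
$z\ne0$, and \eqref{eq:cone} makes this uniform on
$\supp(p\,\nu)\setminus\{0\}$. Hence
\[
  \int\psi(k)\,p(\theta_{k,n})\dd(\tr\sigma_n)(k)\to
  \int\psi\int p\dd(\tr\nu),\qquad
  \int\frac{\psi(k)}{p(\theta_{k,n})}\dd k\to
  \int\psi\int\frac{\dd\theta}{p}.
\]
The Cauchy--Schwarz inequality gives
$\limsup_n\int_J\sqrt{\tr h_n}\le\varepsilon\int\psi$, so
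$\tr h_n\to0$ in measure on $J$. By \eqref{eq:reno},
\[
  \tr h_0(k)\le\lambda^{-n}\|B^{(n)}(\theta_{k,0})\|^2\,\tr h_n(k).
\]
Each entry of $B^{(n)}(\theta_{k,0})$ is a sum of $O(\lambda^n)$
exponentials in $k$ with uniformly separated frequencies. The factor in
front of $\tr h_n$ is thus bounded in $L^1(J)$, and $h_0=0$ a.e.\ on
$J$.
\end{proof}

\section{Overlaps and normal inflations}\label{sec:overlap}

An \emph{overlap} is a triple $o=(i,j,y)$ with $y\in L$ such that
$(I_i+y)\cap I_j$ has positive length, denoted by $|o|$. Pick $x$
uniformly in this intersection, and let $o_n=(i_n,j_n,y_n)$ be the
overlap formed by the tiles of $\varrho^n(I_i+y)$ and $\varrho^n(I_j)$
that contain $\lambda^nx$. This defines a Markov chain on the countable
set of all overlaps. It satisfies
\begin{equation}\label{eq:chain}
  y_n=\lambda y_{n-1}+t_n-u_n ,
\end{equation}
where $t_n\in T_{i_ni_{n-1}}$ and $u_n\in T_{j_nj_{n-1}}$ locate the
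two tiles in their supertiles. No Pisot condition is needed for the
following fact.

\begin{lemma}\label{lem:finite}
Only finitely many overlaps are positive recurrent.
\end{lemma}

\begin{proof}
Let $o=(i,j,y)$ be positive recurrent, and put
$r(o)=1+\bigl|\log|o|\bigr|$. We claim that every embedding
$x\mapsto x^\star$ of $\QQ(\lambda)$ into $\CC$ satisfies
\begin{equation}\label{eq:conj}
  |y^\star|\le C\,r(o),
\end{equation}
with $C$ independent of $o$. If $|\lambda^\star|\ne1$, apply
\eqref{eq:chain} along a cycle through $o$. The largest $|y_n^\star|$
on it is at most
$\max|t^\star-u^\star|/\bigl||\lambda^\star|-1\bigr|$, which suffices.

Now let $|\lambda^\star|=1$, and let the chain start from an arbitrary
overlap $o$ for the moment. If $x$ were uniform in a whole tile, the
triples $(i_{n-1},i_n,t_n)$ would form a finite, irreducible and
aperiodic Markov chain. The mean of $t_n^\star$ would then converge
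exponentially fast, to a limit that does not depend on the tile. Up to
a set of length $O(\lambda^{-n/2})$, the intersection in $o$ is a union
of subtiles of order $\lfloor n/2\rfloor$ of $I_i+y$, and likewise of
$I_j$. So, for some $\kappa<1$, we have
$|\EE_o(t_n^\star-u_n^\star)|\le C\min(1,\kappa^n/|o|)$. Therefore,
\[
  w(o):=y^\star+\sum_{n\ge1}(\lambda^\star)^{-n}\,
  \EE_o(t_n^\star-u_n^\star)
\]
satisfies $|w(o)-y^\star|\le Cr(o)$ and
$\EE_o\,w(o_1)=\lambda^\star w(o)$. Thus $(\lambda^\star)^{-n}w(o_n)$
is a martingale, with increments bounded by $C(r(o_n)+r(o_{n+1}))$.

Return to a positive recurrent $o$, and let $\pi$ be the stationary
distribution of its class. The $n$-th inflation of $o$ consists of
$O(1+\lambda^n|o|)$ overlaps, so the overlaps shorter than
$\varepsilon$ have $\pi$-measure $O(\varepsilon)$. Hence
$r\in L^1(\pi)$. If $\tau$ is the first return time to $o$, the
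expected sum of the absolute increments up to time $\tau$ is at most
$2C\pi(o)^{-1}\int r\dd\pi<\infty$. Optional stopping gives
$w(o)=w(o)\,\EE_o(\lambda^\star)^{-\tau}$. Since $\lambda^\star$ is not
a root of unity, the last expectation differs from $1$. So $w(o)=0$,
and \eqref{eq:conj} follows.

Finally, $|o|$ is a non-zero element of a fixed finitely generated
subgroup of $\QQ(\lambda)$, so its field norm is bounded away from $0$.
Its conjugates are $O(1+\|y\|)$, whence $r(o)=O(\log(2+\|y\|))$. By
\eqref{eq:conj}, we get $\|y\|=O(\log(2+\|y\|))$, so $\|y\|$ is
bounded.
\end{proof}

We call $\varrho$ \emph{normal} with group $G$ if $G$ is a finite group
that acts freely on $\cA$, with $I_{gi}=I_i$ and $T_{gi,gj}=T_{ij}$,
and if every positive recurrent overlap is of the form $(gi,i,0)$. The
permutation matrices $P_g$ of this action then commute with $B$ and, by
unique ergodicity, with $\nu$.

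\begin{prop}\label{prop:cover}
Make the standard choice of $I_i$ and $L$. After replacing $\varrho$ by
a power, there is a primitive normal inflation $\widehat\varrho$ with
the same $\lambda$ and $L$ such that, for suitable fixed points,
$\omega=S\widehat\omega$ holds with a constant matrix $S$.
\end{prop}

\begin{proof}
An \emph{$r$-cell} is the translation class of an ordered $r$-tuple of
tiles with endpoints in $L$ and with a common interior point. We regard
it as a labelled tile, supported on the intersection. Inflating all $r$
tiles dissects the inflated cell into $r$-cells. An \emph{$r$-family}
is a finite set of $r$-cells, each made of $r$ distinct tiles, on which
some power of $\varrho$ induces a primitive inflation. The prototiles
form a $1$-family.

Any two tiles of a cell from a family form a positive recurrent
overlap, because copies of the cell occupy a proportion of its own
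inflations that does not tend to $0$. By Lemma~\ref{lem:finite}, there
is a family $\cC$ with maximal $r$. Let $\widehat\varrho$ be the
inflation on $\cC$, and let $G$ be the group of those permutations of
the $r$ coordinates that preserve $\cC$. It commutes with
$\widehat\varrho$, and it acts freely as the tiles of a cell are
distinct.

Consider a positive recurrent overlap of $\widehat\varrho$ between
cells $c'$ and $c$. By Lemma~\ref{lem:finite}, it lies in a finite set
of $2r$-cells on which a power of $\varrho$ acts primitively. If two
coordinates agree in one of these cells, they agree in its descendants,
hence in all of them. Deleting repeated coordinates thus gives a
family, and only $r$ coordinates can remain. So $c'=gc$ for a
permutation $g$, with offset $0$. Then $g\cC$ meets $\cC$, and
primitivity gives $g\cC=\cC$. This shows that $\widehat\varrho$ is
normal, and so are its powers.

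Take a fixed point of a power of $\widehat\varrho$ in its hull, with a
vertex at $0$. The first coordinates of its cells form a fixed point in
the hull of $\varrho$. Its comb $\omega_i$ is the sum of the
$\widehat\omega_c$ over all cells $c$ whose first tile has type $i$ and
shares its left endpoint with $c$.
\end{proof}

For a matrix $X$ over $\cS$, let $X^\circ$ be obtained by deleting all
coefficients $X_{ij}(y)$ for which $(i,j,y)$ is not an overlap. Limits
of series are understood coefficientwise.

\begin{lemma}\label{lem:limit}
Let $X$ be locally finite. For fixed $i$, $j$ and $y$, and uniformly in
$n\ge k$, one has
\begin{equation}\label{eq:boundary}
  \bigl(\cR^nX-\cR^k((\cR^{n-k}X)^\circ)\bigr)_{ij}(y)=O(\lambda^{-k}).
\end{equation}
If $\varrho$ is normal, then $\cR^nX\to\sum_{g\in G}\gamma_g(X)P_g\nu$,
where $\gamma_g(X)$ is linear in $X$ and depends only on $X^\circ$.
\end{lemma}

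\begin{proof}
Only a finite set of coefficients of $X$, independent of $n$ and $k$,
enters \eqref{eq:boundary}. We may thus assume that $X$ has a single
non-zero coefficient, equal to $1$. Then $\lambda^n(\cR^nX)_{ij}(y)$
counts the pairs of tiles of types $i,j$ and offset $y$, taken from two
given level-$n$ supertiles. The difference in \eqref{eq:boundary}
retains those pairs whose level-$k$ supertiles do not overlap. The
second tile of such a pair lies within bounded distance of an endpoint
of its level-$k$ supertile. This leaves $O(\lambda^{n-k})$ pairs, and
proves \eqref{eq:boundary}.

Under $\cR$, the numbers $X_{ij}(y)\,|o|$ for overlaps $o=(i,j,y)$
evolve as a finite complex distribution of our Markov chain. In the
normal case, the positive recurrent classes are the sets
$\{(gi,i,0)\mid i\in\cA\}$. They are aperiodic, and their stationary
distributions correspond to $(P_g\nu)^\circ$. The convergence theorem
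for countable Markov chains gives $(\cR^nX)^\circ\to Z^\circ$, with
$Z=\sum_g\gamma_g(X)P_g\nu$ as stated. Since $\cR Z=Z$, it remains to
apply \eqref{eq:boundary} to $X-Z$, and to let first $n$ and then $k$
tend to $\infty$.
\end{proof}

Let $\varrho$ be normal, and let $E$ be a minimal self-adjoint
projection of the group algebra $\CC[G]$, acting via the $P_g$. Put
$\nu_E=E\nu=E\nu E\ne0$. Since $E\,\CC[G]\,E=\CC E$,
Lemma~\ref{lem:limit} yields a linear functional $\gamma$ such that
\begin{equation}\label{eq:gamma}
  \cR^nX\longrightarrow\gamma(X)\,\nu_E
  \quad\text{for all locally finite } X=EXE .
\end{equation}

\begin{lemma}\label{lem:RL}
One has $\gamma(\nu_E)=1$. If the measure $\nu_E$ is not singular, then
$\gamma(e_z\nu_E)=0$ for all $z\in L\setminus\{0\}$.
\end{lemma}

\begin{proof}
We have $\cR^n(e_z\nu_E)=e_{\lambda^nz}\,\nu_E$. So $e_{\lambda^nz}$
converges to the constant $\gamma(e_z\nu_E)$ in the weak-$*$ topology
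of $L^\infty(\tr\nu_E)$. Now integrate against the absolutely
continuous part of $\tr\nu_E$, and use the Riemann--Lebesgue lemma.
\end{proof}

\section{Rational correlations}\label{sec:rational}

\subsection{General setup}

A \emph{difference module} is a finite-dimensional $K$-vector space $W$
with a $\varphi$-semilinear self-map, again called $\varphi$, whose
image spans $W$. This map sends bases to bases. Hence
$\varphi$-stable subspaces, called \emph{submodules}, and their
quotients are difference modules as well.

Let $\cM$ be the $K$-span of the $\omega_i$ in $K\otimes_{\cP}\cS$, a
space that contains $K$. By \eqref{eq:reno}, $\cM$ lies in the span of
$\varphi(\cM)$. Comparing dimensions gives equality, so $\cM$ is a
difference module. It carries the sesquilinear \emph{correlation form}
\[
  \langle f\omega,f'\omega\rangle=f\nu f'^{\dagger}
  \in K\otimes_{\cP}\cS .
\]
If $\langle\xi,\xi\rangle=0$, then $\xi=0$. Indeed, a non-zero multiple
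of $\xi$ is then a comb $f\omega$ with $f\in\cP^{\cA}$ and vanishing
autocorrelation, while any non-zero value of $f\omega$ would recur with
positive frequency.

For a sesquilinear form $H$ on a difference module $W$, define $\cR H$
by $(\cR H)(\varphi\xi,\varphi\eta)=\lambda^{-1}\varphi(H(\xi,\eta))$.
This commutes with the restriction to submodules. On Gram matrices with
respect to $\omega$, it is the operator from \eqref{eq:reno}. We call
$H$ \emph{invariant} if $\cR H=H$, which holds for the correlation
form, and \emph{rational} if its values lie in $K$. The rational forms
on $W$, with the map $\cR$, make up a difference module $\cF(W)$. We
call a simple module \emph{self-dual} if it has a non-zero invariant
rational form.

We need two results from algebra. Over a field of characteristic $0$
with an automorphism whose fixed field is $\CC$, the rigid abelian
tensor category generated by a difference module is equivalent to the
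category of representations of a complex linear algebraic group
\cite[Sec.~1.4]{PS}. In the latter, tensor products of semisimple
objects are semisimple \cite{Chev}.

\begin{lemma}\label{lem:semi}
If $W$ is simple, then $\cF(W)$ is semisimple.
\end{lemma}

\begin{proof}
Up to the scalar $\lambda^{-1}$, the module $\cF(W)$ is the tensor
product of the dual and the conjugate dual of $W$, both of which are
simple. The quoted results apply over the field
$K_\infty=\bigcup_n\varphi^{-n}(K)$. The extension to $K_\infty$ does
not change the lattice of submodules, because a submodule $V$ over
$K_\infty$ is defined over some $\varphi^{-n}(K)$, and then
$V=\varphi^n(V)$ is defined over $K$.
\end{proof}

\subsection{The normal case}

In this subsection, $\varrho$ is normal and $E$ is as in
\eqref{eq:gamma}. The entries of $E\omega=B\varphi(E\omega)$ span a
submodule $\cM_E$. If $E$ runs through a complete orthogonal system of
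minimal projections, these submodules are mutually orthogonal for the
correlation form, and $\cM=\bigoplus_E\cM_E$. A rational form on
$\cM_E$ is determined by its Gram matrix $X=EXE$ with respect to
$E\omega$.

\begin{lemma}\label{lem:unique}
Any invariant rational form $H$ on a submodule $W\subset\cM_E$ is a
constant multiple of the correlation form. In particular, only the
first factor of a composition series of $\cM_E$ can be self-dual.
\end{lemma}

\begin{proof}
Extend $H$ to a rational form on $\cM_E$ in any way. Choose $q\in\cP$
with constant coefficient $1$ such that the Gram matrix $X$ of $qH$ is
polynomial. Let $\xi=fE\omega$ and $\eta=f'E\omega$ lie in $W$, scaled
so that $f$, $f'$ and $H(\xi,\eta)$ are polynomial. Invariance gives
$f(\cR^nX)f'^\dagger=\varphi^n(q)H(\xi,\eta)$. Since
$\varphi^n(q)\to1$, Eq.~\eqref{eq:gamma} yields
$H(\xi,\eta)=\gamma(X)\langle\xi,\eta\rangle$.

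If $W/W_0$ is self-dual, its form pulls back to a non-zero $H$ that
vanishes on $W_0$. Then the correlation form vanishes on $W_0$, so
$W_0=0$.
\end{proof}

The next result is the main step. We cut a polynomial piece out of a
multiple of $\nu_E$, by a count like the one that proves the Ore
condition for amenable group rings.

\begin{prop}\label{prop:key}
If $\nu_E$ is not singular, then $\cM_E$ has a unique simple submodule
$U_E$. It is self-dual, and the correlation form is rational on it.
\end{prop}

\begin{proof}
No non-zero polynomial annihilates the absolutely continuous part of
$\nu_E$, so $\cM_E\ne0$. By Lemma~\ref{lem:unique}, it suffices to show
that any simple submodule $W$ is self-dual.

Since $\gamma$ only sees overlaps, there is a constant $D$ such that,
for all $n\ge0$ and $z\in L$, the number $\gamma(e_{-z}\cR^nY)$ depends
only on the coefficients $Y(x)$ with $|x-\lambda^{-n}z|\le D$. The
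kernel of the map $K^{\cA}\to\cM_E$, $v\mapsto vE\omega$, has a basis
of polynomial rows $v$ with $v\nu_E=0$ in $\cS^{\cA}$. Enlarge $D$ so
that these rows are supported in $[-D,D]$.

Consider the polynomials $Q$ supported in $\{\|x\|\le R\}$. They form a
space of dimension at least $cR^d$. By \eqref{eq:cone}, a coefficient
of $Q\nu_E$ at a point $y$ with
\begin{equation}\label{eq:gap}
  R<|y|\le R+3D
\end{equation}
can only be non-zero if $\|y\|=O(R)$. As \eqref{eq:gap} describes two
slabs of fixed width in $L\otimes\RR$, there are $O(R^{d-1})$ such
points. For large $R$, we can therefore choose $Q\ne0$ such that
$Q\nu_E$ vanishes at all $y$ that satisfy \eqref{eq:gap}. Let $X=EXE$
be the part of $Q\nu_E$ with $|y|\le R$. It is a polynomial matrix.

For each basis row $v$, the series $vX$ and $v(Q\nu_E-X)$ have disjoint
supports and sum to $0$. So $vX=0$, and likewise $Xv^\dagger=0$. Hence
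$X$ is the Gram matrix of a rational form on $\cM_E$, whose restriction
to $W$ we call $H$. Next, we claim that
\begin{equation}\label{eq:read}
  \gamma(e_{-z}\cR^nX)=\bigl(\varphi^n(Q)\bigr)(z)
  \quad\text{for all $n\ge0$ and $z\in L$}.
\end{equation}
If $|\lambda^{-n}z|>R+D$, both sides vanish. Otherwise, the gap allows
us to replace $X$ by $Q\nu_E$. As $\cR^n(Q\nu_E)=\varphi^n(Q)\nu_E$,
the claim then follows from Lemma~\ref{lem:RL}.

Let $V\subset\cF(W)$ be the submodule spanned by the forms $\cR^nH$,
and put
\[
  \varGamma\colon V\longrightarrow K,\qquad
  \varGamma\Bigl(\sum_nq_n\cR^nH\Bigr)=\sum_nq_n\varphi^n(Q).
\]
To see that this is well defined, suppose that $\sum_nq_n\cR^nH=0$,
where we may take $q_n\in\cP$. The form with Gram matrix
$Y=\sum_nq_n\cR^nX$ then vanishes on $W$, and so do those with Gram
matrices $\cR^k(e_{-z}Y)$. For a polynomial row $f$ with
$0\ne fE\omega\in W$, Eq.~\eqref{eq:gamma} gives
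$\gamma(e_{-z}Y)\,f\nu_Ef^\dagger=0$. So $\gamma(e_{-z}Y)=0$ for all
$z$, which means $\sum_nq_n\varphi^n(Q)=0$ by \eqref{eq:read}.

The map $\varGamma$ is $K$-linear and non-zero, and
$\varGamma\circ\cR=\varphi\circ\varGamma$. Thus the trivial module $K$
is a subquotient of $\cF(W)$. By Lemma~\ref{lem:semi}, it is also a
submodule, which says that $W$ is self-dual.
\end{proof}

\begin{prop}\label{prop:field}
If $\nu_E$ is not singular, and $E$ belongs to the irreducible
character $\chi$ of $G$, then $\lambda$ lies in the field $\QQ(\chi)$
generated by the values of $\chi$.
\end{prop}

\begin{proof}
Put $F=\QQ(\chi)$. The central projection $E_\chi$ has entries in $F$.
It is an orthogonal sum of minimal projections $E'$ that are unitarily
conjugate to $E$ in $\CC[G]$, so no $\nu_{E'}$ is singular. The entries
of $E_\chi\omega$ span $\bigoplus_{E'}\cM_{E'}$. By
Proposition~\ref{prop:key}, the sum of all simple submodules of this
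module is $U=\bigoplus_{E'}U_{E'}$. The correlation form is rational
and non-degenerate on $U$.

The group $\mathrm{Aut}(\CC/F)$ acts on the coefficients of series. It
commutes with $\varphi$ and fixes $E_\chi\omega$, so it preserves $U$.
The reduced echelon basis of $\{f\in K^{\cA}\mid fE_\chi\omega\in U\}$
is then fixed, so $U$ has a basis $\xi=(\xi_1,\dots,\xi_r)^T$ of fixed
elements. Write $\xi=b\,\varphi(\xi)$. The entries of $b$ are fixed as
well, so they are rational functions with coefficients in $F$. The Gram
matrix $H$ of $\xi$ satisfies $\lambda H=b\,\varphi(H)b^\dagger$,
whence
\[
  \lambda^r\det H=\det b\;\overline{\det b}\;\varphi(\det H).
\]
Taking the coefficient at the largest exponent $x\in L\subset\RR$
extends to a $\varphi$-invariant homomorphism $K^\times\to\CC^\times$.
Since $\overline{F}=F$, it gives $\lambda^r\in F$, and thus
$\lambda\in F$.
\end{proof}

\subsection{The general case}

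We now descend from the normal cover.

\begin{prop}\label{prop:general}
Let $\varrho$ be primitive, with the standard choice of $I_i$ and $L$,
and let $\nu$ not be singular. Then $\lambda$ lies in a cyclotomic
field. Moreover, for a power of $\varrho$ and a suitable fixed point,
$\cM$ has a non-zero submodule on which the correlation form is
rational.
\end{prop}

\begin{proof}
Proposition~\ref{prop:cover} makes $\cM$ a submodule of
$\widehat{\cM}=\bigoplus_E\widehat{\cM}_E$, with
$\nu=\sum_ES\widehat\nu_ES^\dagger$. Some summand
$S\widehat\nu_ES^\dagger$ is not singular. Then neither is
$\widehat\nu_E$, and Proposition~\ref{prop:field} gives the first
claim. Also, $\cM$ has a non-zero projection to $\widehat{\cM}_E$,
which contains $U_E$. So $\cM$ has a self-dual composition factor.

Let $\widehat U$ be the sum of the self-dual simple submodules of the
summands of $\widehat{\cM}$. By Lemma~\ref{lem:unique}, there is at
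most one in each summand, the correlation form is rational on
$\widehat U$, and $\widehat{\cM}/\widehat U$ has no self-dual
composition factor. By the Jordan--H\"older theorem, $\cM$ does not
embed into this quotient. Hence $\cM\cap\widehat U\ne0$.
\end{proof}

\section{Spectral consequences}\label{sec:main}

As in \cite{BeSo}, the eigenvalue condition comes from the behaviour
near the wave number $0$. To get there, we need a square root bound of
Rudin--Shapiro type.

\begin{lemma}\label{lem:root}
If $f\in\cP^{\cA}$ and $f\nu f^\dagger\in\cP$, then
$\|f(\theta)B^{(n)}(\theta)\|=O(\lambda^{n/2})$, uniformly in
$\theta\in\TT$.
\end{lemma}

\begin{proof}
For $\psi\in C^\infty_{\mathsf c}(\RR)$ and $R\ge1$, put
$u(t)=\sum_x(f\omega)(x)\,e_x(\theta)\,\psi\bigl(\frac{x-t}{R}\bigr)$.
Since the autocorrelation of $f\omega$ has finite support, the mean of
$|u|^2+R^2|u'|^2$ over $\RR$ is $O(R)$, uniformly in $\theta$. On any
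interval of length $R$, this function is determined by a patch of size
$O(R)$, and that patch recurs with gaps $O(R)$ by linear repetitivity.
So its mean over every such interval is $O(R)$ as well. Sobolev's
inequality now gives $\sup_t|u(t)|=O(\sqrt R\,)$.

Let $\eta$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on
$[1,\infty)$. Put $\psi_0(x)=\eta(x)-\eta(x-1)$ and
$\psi_1(x)=\eta(2x)-\eta(x)$. If $b-a=R\ge1$ and $R_j=2^{-j}R$, the
telescoping sum
\[
  \psi_0\Bigl(\frac{x-a}{R}\Bigr)+\sum_{j\ge0,\;R_j\ge2}
  \Bigl(\psi_1\Bigl(\frac{x-a}{R_j}\Bigr)
  -\psi_1\Bigl(\frac{x-b}{R_j}\Bigr)\Bigr)
\]
is uniformly bounded, and equals $1_{[a,b]}(x)$ except within distance
$2$ of $a$ and $b$. Summing a geometric series, we obtain
$\sum_{x\in[a,b]}(f\omega)(x)e_x(\theta)=O(\sqrt R\,)$. Up to a phase
and a bounded error, each entry of $f(\theta)B^{(n)}(\theta)$ is such a
sum over a level-$n$ supertile.
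\end{proof}

\begin{prop}\label{prop:eigen}
If the correlation form is rational on a submodule $U\subset\cM$ of
dimension $r\ge1$, then $M$ has at least $r$ eigenvalues of modulus
$\sqrt\lambda$, counted with multiplicity.
\end{prop}

\begin{proof}
Let $N\subset N'\subset K^{\cA}$ be the preimages of $0$ and $U$ under
$f\mapsto f\omega$. Choose a polynomial basis of $N$, and complete it
to one of $N'$ by polynomial rows $f_1,\dots,f_r$ such that all
$f_a\nu f_b^\dagger$ lie in $\cP$. Let $\TT_0$ be the open set where
all these rows are linearly independent and the matrix
$(f_a\nu f_b^\dagger)$ is invertible, hence positive definite. Its
complement lies in the zero set of a non-zero polynomial. For
$\theta\in\TT_0$, evaluation gives subspaces
$N(\theta)\subset N'(\theta)\subset\CC^{\cA}$, and a positive
semi-definite Hermitian form $H_\theta$ on $N'(\theta)$ with kernel
$N(\theta)$.

By a dimension count, the kernel of $v\mapsto v\varphi(\omega)$ is
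spanned by $\varphi(N)$. Since $f\omega=fB\varphi(\omega)$, right
multiplication by $B$ maps $N$ and $N'$ into the spans of $\varphi(N)$
and $\varphi(N')$. If $\theta,A\theta\in\TT_0$, the matrix $B(\theta)$
thus maps $N(\theta)$ into $N(A\theta)$ and $N'(\theta)$ into
$N'(A\theta)$. The invariance of the correlation form reads
\begin{equation}\label{eq:iso}
  H_{A\theta}\bigl(vB(\theta),vB(\theta)\bigr)=\lambda H_\theta(v,v)
  \quad\text{for } v\in N'(\theta).
\end{equation}
By ergodicity, there is a point $\theta'$ whose forward orbit is dense
and stays in $\TT_0$. The rows
$\lambda^{-n/2}f_a(\theta')B^{(n)}(\theta')$ are bounded by
Lemma~\ref{lem:root}. By \eqref{eq:iso}, they form a basis of
$N'(A^n\theta')/N(A^n\theta')$ whose Gram matrix does not depend on
$n$. Consequently,
\begin{equation}\label{eq:lower}
  H_\theta(v,v)\ge c\,\dist\bigl(v,N(\theta)\bigr)^2
  \quad\text{for } v\in N'(\theta)
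\end{equation}
holds along the orbit with a fixed $c>0$, and then on all of $\TT_0$ by
continuity.

Now restrict to the line of characters $x\mapsto\ee^{2\pi\ii kx}$. A
non-zero polynomial becomes a non-zero entire function of $k$, so all
small real $k\ne0$ give points of $\TT_0$. Convergent power series form
a discrete valuation ring. The flag $N(k)\subset N'(k)$ therefore has
an adapted basis that is analytic and linearly independent at $k=0$. In
the induced basis of $N'(k)/N(k)$, the map $B(k)$ has an analytic
$r\times r$ matrix $b(k)$, where $b(0)$ is the action of $B(0)=M$ on an
invariant subquotient. The Gram matrix $H(k)$ is meromorphic at $0$. By
\eqref{eq:iso} and \eqref{eq:lower}, there is a $c'>0$ such that
\[
  \lambda H(k)=b(k)H(\lambda k)b(k)^\dagger
  \quad\text{and}\quad H(k)\ge c'
\]
for small real $k\ne0$. Write $H(k)=k^{-p}(H_*+O(k))$ with $H_*\ne0$.
The inequality shows that $p\ge0$ is even and that $H_*\ge0$. The
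equation gives $b(0)H_*b(0)^\dagger=\lambda^{1+p}H_*$, so $b(0)$ has
spectral radius at least $\lambda^{(1+p)/2}$. This cannot exceed
$\lambda$, whence $p=0$. Then $H_*$ is positive definite, and
$\lambda^{-1/2}b(0)$ is similar to a unitary matrix.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\varrho$ be a primitive aperiodic inflation rule on $\RR$, with
substitution matrix $M$ and multiplier $\lambda$. The following
properties are equivalent.
\begin{enumerate}
\item The dynamical spectrum, with natural tile lengths, has an
  absolutely continuous component.
\item The spectrum of\/ $\XX_s$ has such a component for some, or
  equivalently for every, admissible $s$.
\item There are finitely supported complex measures $f_i$ on $\RR$ such
  that the autocorrelation of\/ $\sum_if_i*\delta_{\vL_i}$ is non-zero
  and has finite support.
\end{enumerate}
If they hold, then $\lambda$ lies in a cyclotomic field, and $M$ has an
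eigenvalue of modulus $\sqrt\lambda$.
\end{theorem}

\begin{proof}
Under (3), the diffraction of the decorated tiling is non-zero and
absolutely continuous, so (1) holds by Dworkin's argument. Also, (1) is
the case $s=\mathrm{id}$ of (2). Suppose that some $\XX_s$ has an
absolutely continuous component. Then $\nu$ is not singular by
Lemma~\ref{lem:torus}, and Propositions~\ref{prop:general}
and~\ref{prop:eigen} give the last two assertions. Clearing
denominators in Proposition~\ref{prop:general}, we get a row
$f\in\cP^{\cA}$ with $0\ne f\nu f^\dagger\in\cP$. This proves (3) and,
by Lemma~\ref{lem:torus}, also (2) for every admissible $s$.
\end{proof}

For constant length, the eigenvalue condition is the theorem of
\cite{BeSo}. The arithmetic condition shows, for instance, that the
spectrum is singular whenever $\lambda$ has a non-real conjugate. This
covers all inflations with a Salem multiplier, on alphabets of any
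size.

\begin{coro}\label{coro:irred}
Let a primitive substitution on at least two letters have a
characteristic polynomial that is irreducible over $\QQ$. Then its
symbolic shift has singular spectrum, and so does its tiling flow for
every choice of positive tile lengths.
\end{coro}

\begin{proof}
As $\lambda$ is irrational, the substitution is aperiodic. The $\ell_i$
form a $\QQ$-basis of $\QQ(\lambda)$, so all positive lengths come from
an admissible $s$. The shift has singular spectrum if and only if the
flow with unit lengths does.

Suppose that some $\XX_s$ has an absolutely continuous component. By
Theorem~\ref{thm:main}, the real field $\QQ(\lambda)$ is Galois over
$\QQ$. The eigenvalue of modulus $\sqrt\lambda$ is then of the form
$\sigma(\lambda)\in\RR$ for an automorphism $\sigma$. From
$\sigma(\lambda)^2=\lambda$, we get $\sigma^{-1}(\lambda)=\lambda^2$.
But no conjugate of $\lambda$ exceeds $\lambda$.
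\end{proof}

\section{Twisted extensions}\label{sec:twist}

\subsection{Singular extensions}

Let a finite group $G$ act freely on $\cA$ and commute with the
substitution. Identifying the letters in each orbit gives a \emph{base}
inflation, and we call $\varrho$ a \emph{twisted extension} of it by
$G$. For $|G|=2$, this is the bar swap symmetry of \cite{BG}.

\begin{theorem}\label{thm:twist}
Let $\varrho$ be a primitive aperiodic twisted extension by $G$ of an
inflation with pure point spectrum. Then $\varrho$ has singular
spectrum unless $\lambda\in\QQ(\chi)\subset\QQ(\ee^{2\pi\ii/|G|})$ for
some irreducible character $\chi$ of $G$. In particular, the spectrum
is singular if $\lambda$ is irrational and $|G|\in\{2,3,4,6\}$, or if\/
$\QQ(\lambda)=\QQ(\sqrt2\,)$ and $8\nmid|G|$.
\end{theorem}

\begin{proof}
We may assume that $\lambda$ is irrational. By Lemma~\ref{lem:torus}
and Proposition~\ref{prop:field}, it suffices to show that $\varrho$ is
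normal with group $G$, for a suitable choice of $I_i$ and $L$. Let
$\cT$ be the base tiling underlying our fixed point. For $I_i$, take a
tile of $\cT$ of type $Gi$, the same one for the whole orbit. Let $L$
be generated by the return vectors of $\cT$, that is, by the
translations between tiles of equal type. Then $\lambda L$, the sets
$T_{ij}$ and the sets $\vL_i$ all lie in $L$.

As the base has pure point spectrum, $\lambda$ is a Pisot number, and
the overlap criterion of \cite{Sol,LMS} applies. It states that the
tiles common to $\cT$ and $\cT+\lambda^ny$ cover a set whose density
tends to $1$, for each return vector $y$. By the triangle inequality,
this extends to all $y\in L$. Any overlap $(i,j,y)$ projects to a pair
of tiles from $\cT+y$ and $\cT$, and this pair recurs with positive
frequency. Hence the Markov chain almost surely reaches the closed set
of overlaps of the form $(gi,i,0)$, and no other overlap is recurrent.
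\end{proof}

For the twisted silver mean chain, this recovers the singularity proved
in \cite{BG}, without computing any correlation coefficient.

\subsection{Examples with a Lebesgue component}

Over $\QQ(\sqrt2\,)$, the first order left open by
Theorem~\ref{thm:twist} is $8$. We realise it by a weighted version of
the Hadamard matrix constructions in \cite{Frank,CGS,FM}. Take the $32$
letters $a_n,b_n,c_n,d_n$ with $n\in\ZZ/8\ZZ$. Let $a_n$ and $d_n$ have
length $\sqrt2$, and let $b_n$ and $c_n$ have length $1$. Define two
rules that commute with the shift of all indices by
\begin{align*}
  \varrho_1&:\; a_0\mapsto a_1b_0c_2d_7,& b_0&\mapsto a_4b_0c_0,&
  c_0&\mapsto b_0c_4d_4,& d_0&\mapsto a_7b_0c_6d_1,\\
  \varrho_0&:\; a_0\mapsto a_0d_0,& b_0&\mapsto b_0c_0,&
  c_0&\mapsto b_0c_4,& d_0&\mapsto a_0d_4,
\end{align*}
and put $\varrho_2=\varrho_1\circ\varrho_0$. The rules $\varrho_1$ and
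$\varrho_2$ have the multipliers $2+\sqrt2$ and $4+2\sqrt2$. Both are
primitive, because their bases are, the image of $a_0$ contains $a_1$,
and that of $b_0$ contains $b_0$. They are aperiodic, as the
multipliers are irrational.

\begin{theorem}\label{thm:ex}
Let $\zeta=\ee^{\pi\ii/4}$. For both $\varrho_1$ and $\varrho_2$, the
Dirac comb with weight $\zeta^n$ on the left endpoint of each tile
$a_n$ has a positive multiple of Lebesgue measure as its diffraction.
The rule $\varrho_1$ is a twisted extension by $\ZZ/8\ZZ$ of a pure
point inflation, while the tiling flow of $\varrho_2$ is weakly mixing.
\end{theorem}

\begin{proof}
Let $\xi$ be the column of the four combs
$\sum_n\zeta^n\omega_{\alpha_n}$ with $\alpha\in\{a,b,c,d\}$. For
$\varrho_1$, we have $\xi=B_1\varphi(\xi)$, where
\[
  B_1=\mathrm{diag}(1,e_{\sqrt2},e_{1+\sqrt2},e_{2+\sqrt2})\;V\,
  \mathrm{diag}(1,1,e_{-\sqrt2},1),\qquad
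  V=\begin{pmatrix}\zeta&-1&0&\bar\zeta\\ 1&1&1&1\\
  \ii&1&-1&-\ii\\ \bar\zeta&0&-1&\zeta\end{pmatrix}.
\]
Let $\varDelta=\mathrm{diag}(\sqrt2,1,1,\sqrt2\,)$. Using
$\sqrt2\,\zeta=1+\ii$, one checks that
$V^\dagger\varDelta V=(2+\sqrt2\,)\varDelta$. Hence
\begin{equation}\label{eq:unitary}
  B_1\varDelta^{-1}B_1^\dagger=\lambda\varDelta^{-1}.
\end{equation}
The corresponding matrix for $\varrho_0$ consists of two Rudin--Shapiro
blocks, and satisfies this identity with the factor $2$. So
\eqref{eq:unitary} also holds for $\varrho_2$ and for all powers of
both rules, with their respective matrices and multipliers.

The constant terms on the diagonal of \eqref{eq:unitary} show that the
inverse tile lengths form a right Perron--Frobenius eigenvector of the
base. The densities of the four base tiles are thus the diagonal
entries of $c\varDelta^{-1}$ for some $c>0$. Let $X$ be the correlation
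matrix of $\xi$ minus $c\varDelta^{-1}$. It is locally finite and
satisfies $X=\lambda^{-1}B_1\varphi(X)B_1^\dagger$. Distinct tiles of a
tiling do not overlap, so $X^\circ=0$. The counting argument for
\eqref{eq:boundary} is not affected by weights of modulus $1$, and with
$k=n\to\infty$ it gives $X=0$. So the first comb has the
autocorrelation $(c/\sqrt2\,)\,\delta_0$, which proves the first claim.

In the base of $\varrho_1$, the letters $a$ and $d$ have the same
image, so merging them is a conjugacy by recognisability. The letters
$b$ and $c$ only occur in the block $bc$, which we treat as one tile
$u$. This leads to the binary Pisot rule $a\mapsto aua$,
$u\mapsto auua$, which has pure point spectrum by \cite{HS}. Finally,
$4+2\sqrt2$ has the conjugate $4-2\sqrt2>1$ and is not a Pisot number.
So the flow of $\varrho_2$ is weakly mixing by \cite{Sol}.
\end{proof}

\begin{remark}
The two necessary conditions in Theorem~\ref{thm:main} are not
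sufficient, even for constant length \cite{BeSo}. We do not know which
real abelian fields, other than $\QQ$ and $\QQ(\sqrt2\,)$, are
generated by the multiplier of an inflation with an absolutely
continuous component.
\end{remark}

\begin{remark}
When the characteristic polynomial is reducible, unit tile lengths need
not be admissible. Theorem~\ref{thm:main} then applies to the inflation
tiling, but makes no claim about the symbolic shift. This case remains
open, as does the extension to higher dimensions.
\end{remark}

\end{document}
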